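\documentclass[a4paper,reqno,10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lema}[thm]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\theoremstyle{remark}
\newtheorem*{ques}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EC}{\widehat{\mathbb{C}}}
\newcommand{\MP}{\mathcal{P}}
\newcommand{\IMG}{\textup{IMG}}
\newcommand{\diam}{\textup{diam}}

\begin{document}

\title[Free subgroups of iterated monodromy groups]{Free subgroups and non-amenability of iterated monodromy groups of polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the iterated monodromy group of a polynomial can contain a non-abelian free subgroup, and hence can be non-amenable. This happens in every degree, and even for real quadratic polynomials whose critical orbit closure is a Cantor set. We also show that the group maps onto a free group of infinite rank whenever the Julia set is disconnected and contains a dense critical orbit. Moreover, we prove that free subgroups do not occur for semi-hyperbolic rational maps, and that infinite Kazhdan subgroups do not occur for any rational map.
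\end{abstract}

\maketitle

\section{Introduction}

Let $f:\EC\to\EC$ be a rational map of degree at least two. Its \emph{post-critical set} $P(f)$ is the closure of the union of the forward orbits of the critical values. Every loop in $\EC\setminus P(f)$ based at a point $t$ permutes each of the sets $f^{-n}(t)$ by monodromy. Following \cite{BGN03} and \cite{Ne05}, the resulting group of automorphisms of the tree of preimages of $t$ is called the \emph{iterated monodromy group} of $f$ and is denoted by $\IMG(f)$.

These groups are an important source of amenable groups. Bartholdi and Vir\'{a}g proved that $\IMG(z^2-1)$ is amenable \cite{BV05}. This was extended to all post-critically finite polynomials by Bartholdi, Kaimanovich and Nekrashevych \cite{BKN10}, and to post-critically finite rational maps with non-empty Fatou set by Matte Bon, Nekrashevych and Zheng \cite{MNZ23}. Further amenable groups coming from complex dynamics can be found in \cite{JNS16}. The simplest obstruction to amenability is a free subgroup (in this paper free groups are always non-abelian). Nekrashevych proved that it is absent for expanding coverings, and in particular for all post-critically finite rational maps \cite{Ne10}.

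Much less is known when $P(f)$ is infinite. The closest earlier result is also due to Nekrashevych: free subgroups can appear if the iterates of one map are replaced by the compositions of a suitable sequence of different polynomials \cite{Ne09}. As far as we know, it has been open whether the iterated monodromy group of a single rational map can contain a free subgroup, or even be non-amenable. We show that this happens already in the real quadratic family $Q_c(z)=z^2+c$.

\begin{thmx}\label{thm-quad}
There exists $c\in\R$ such that $P(Q_c)\cap\C$ is a Cantor set and $\IMG(Q_c)$ contains a free subgroup. Complex parameters with these two properties accumulate at every point of the boundary of the Mandelbrot set. Moreover, in every degree $d\geq 2$ there is a polynomial $f$ such that $P(f)$ is totally disconnected and $\IMG(f)$ contains a free subgroup.
\end{thmx}

This property cannot be read from the monodromy groups of the individual iterates, since these finite groups are the same for all quadratic polynomials with infinite critical orbit \cite{Pi13}. Our proof attaches a positive integer to a loop, and shows that it decreases when the loop is pulled back through a well placed critical point. A recurrent critical orbit can be used in this way again and again. We construct one real example, and then carry it to other maps by quadratic-like renormalization.

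For disconnected Julia sets the same mechanism gives a stronger conclusion under a simple hypothesis. We denote the Julia set by $J(f)$ and the filled Julia set by $K(f)$, and take the base point in the basin of infinity.

\begin{thmx}\label{thm-dense}
Let $f$ be a polynomial such that $J(f)$ is disconnected and contains a dense critical orbit. Then $\IMG(f)$ maps onto $\pi_1(\C\setminus K(f))$, which is a free group of infinite rank. In particular, $\IMG(f)$ contains a free subgroup.
\end{thmx}

A generic parameter in a bifurcation locus has a critical orbit which is dense in the Julia set (see Lemma \ref{lem:generic}). Therefore, outside the connectedness locus, a generic bifurcating polynomial has a non-amenable iterated monodromy group.

Recall that a rational map is \emph{semi-hyperbolic} if it has no parabolic cycles and no recurrent critical points in the Julia set. The post-critical set of such a map may still be uncountable. The next result shows that the free subgroups above are caused by recurrence and not by the size of $P(f)$.

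\begin{thmx}\label{thm-semi}
The iterated monodromy group of a semi-hyperbolic rational map has no free subgroups.
\end{thmx}

We do not know the answer to the following question.

\begin{ques}
Is the iterated monodromy group of a rational map amenable whenever it has no free subgroups?
\end{ques}

The other classical obstruction to amenability is an infinite subgroup with Kazhdan's property (T). We can exclude it without any assumption on the critical orbits.

\begin{thmx}\label{thm-T}
For every rational map $f$, each subgroup of $\IMG(f)$ with property \textup{(T)} is finite.
\end{thmx}

\section{Definitions and basic tools}

In this section we fix the terminology, collect the facts about quadratic polynomials that will be needed, and then prove the lemma on which Theorems \ref{thm-quad} and \ref{thm-dense} are based.

\subsection{Iterated monodromy groups}

Let $f$ be a rational map, $t\in\EC\setminus P(f)$, and let $\Omega$ be the component of $\EC\setminus P(f)$ containing $t$. The \emph{tree of preimages} $T$ has $f^{-n}(t)$ as its $n$-th level, and a vertex $x$ of level $n\geq1$ is joined to the vertex $f(x)$ of level $n-1$. Its boundary $\partial T$ is the set of backward orbits $(t_n)_{n\geq0}$ of $t$. The group $\pi_1(\Omega,t)$ acts on $T$ by path lifting, and $\IMG(f)$ is its quotient by the kernel of this action. Theorems \ref{thm-semi} and \ref{thm-T} hold for every choice of $t$.

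A compact totally disconnected set does not separate any domain in $\EC$. Hence if $P(f)$ is totally disconnected, then $\IMG(f)$ does not depend on $t$ up to isomorphism, and every loop can be pushed off $P(f)$ by an arbitrarily small homotopy.

By a \emph{curve} we mean a smoothly immersed closed curve, parametrized by $[0,1]$. Let $F:W\to V$ be a proper holomorphic map and $\gamma\subset V$ a curve avoiding its critical values. A \emph{lift} of $\gamma$ is a path $\widetilde\gamma:[0,1]\to W$ with $F\circ\widetilde\gamma=\gamma$. We say that $F$ \emph{opens} $\gamma$ if some lift is not closed. This depends only on the free homotopy class of $\gamma$ in the complement of the critical values. A curve in $\Omega$ is non-trivial in $\IMG(f)$ if and only if it is opened by some iterate of $f$.

\subsection{Misiurewicz parameters and quadratic-like mappings}

A \emph{quadratic-like mapping} is a proper holomorphic map $g:U\to V$ of degree two between Jordan domains $U\Subset V$. We refer to \cite{DH85} for hybrid equivalence. We only use that it provides a topological conjugacy between neighborhoods of the filled Julia sets. Let $M$ be the Mandelbrot set.

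\begin{thm}[{\cite[Chapters IV and V]{DH85}, see also \cite{Mc00}}]\label{thm:DH}
The following statements hold.
\begin{enumerate}
\item[(a)] Let $p_c$ be a repelling periodic point of $Q_c$ depending holomorphically on $c$ near $c_0$. If $Q_{c_0}^{m}(0)=p_{c_0}$, then $c\mapsto Q_c^{m}(0)-p_c$ has a simple zero at $c_0$.
\item[(b)] Let $c_*\in M\setminus\{1/4\}$. The parameters $c$ for which an iterate of $Q_c$ has a quadratic-like restriction hybrid equivalent to $Q_{c_*}$ accumulate at every point of $\partial M$.
\item[(c)] Let $g_\lambda:U_\lambda\to V$ be an analytic family of quadratic-like mappings with critical point $0$, defined near a closed disk $\overline\Delta$. Suppose that for $\lambda\in\partial\Delta$ the point $g_\lambda(0)$ lies outside $U_\lambda$ and winds once around $0$. Then for each $c_*\in M$ some $g_\lambda$ is hybrid equivalent to $Q_{c_*}$.
\end{enumerate}
\end{thm}

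\subsection{Crossing numbers of curves}

Let $\gamma$ be a curve in $\C$ and $Z$ a finite set disjoint from $\gamma$. We say that $\gamma$ is \emph{essential} for $Z$ if it is not null-homotopic in $\C\setminus Z$. If moreover $\gamma$ is not essential for any proper subset of $Z$, then $Z$ is called \emph{tight} for $\gamma$.

\begin{defi}[{Crossing number}]
A \emph{ray} is a properly embedded copy of $[0,\infty)$ which is smooth except possibly at its initial point. A \emph{cut system} for $Z$ is a family of pairwise disjoint rays $(r_z)_{z\in Z}$, where $r_z$ starts at $z$. The \emph{crossing number} $\|\gamma\|_Z$ is the minimum, over all cut systems transverse to $\gamma$, of the number of $s\in[0,1)$ such that $\gamma(s)\in\bigcup_z r_z$.
\end{defi}

The following properties will be used freely.
\begin{itemize}
\item In these definitions $\C$ can be replaced by any simply connected domain $V\subset\C$ containing $\gamma\cup Z$, since there is a diffeomorphism $V\to\C$ which is the identity near $\gamma\cup Z$.
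\item If $Z'\subset Z$, then $\|\gamma\|_{Z'}\leq\|\gamma\|_Z$.
\item A small motion of $Z$ together with a $C^1$-small perturbation of $\gamma$ preserves tightness and does not increase the crossing number.
\end{itemize}

\begin{lema}[{Reduction lemma}]\label{lem:reduction}
Let $F:W\to V$ be a proper holomorphic map of finite degree between simply connected domains in $\C$, and let $\gamma\subset V$ be a curve avoiding the critical values of $F$. Suppose that $Z\subset V$ is tight for $\gamma$ and contains a critical value of $F$. If $F$ does not open $\gamma$, then some lift $\widetilde\gamma$ is essential for $F^{-1}(Z)$ and satisfies
\begin{equation*}
\|\widetilde\gamma\|_{F^{-1}(Z)}<\|\gamma\|_Z.
\end{equation*}
\end{lema}

\begin{proof}
Let $\omega$ be a critical point with $v:=F(\omega)\in Z$. Take a cut system $(r_z)$ in $V$ realizing $\|\gamma\|_Z$. After a modification away from $\gamma$, the rays contain no critical values other than their initial points.

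The curve $\gamma$ meets $r_v$. Otherwise $V\setminus r_v$ would be a simply connected domain containing $\gamma$ and $Z\setminus\{v\}$. By tightness, $\gamma$ would be null-homotopic in $(V\setminus r_v)\setminus Z$, and so it would not be essential for $Z$. Choose $s_0\in[0,1)$ with $\gamma(s_0)\in r_v$.

There are at least two lifts $r'$ and $r''$ of $r_v$ starting at $\omega$. Let $\widetilde\gamma$ be the lift of $\gamma$ with $\widetilde\gamma(s_0)\in r'$. It is closed by assumption. It is essential for $F^{-1}(Z)$, since a null-homotopy in $W\setminus F^{-1}(Z)$ would project to a null-homotopy of $\gamma$ in $V\setminus Z$.

For each $x\in F^{-1}(Z)$ choose one lift of $r_{F(x)}$ starting at $x$, and for $x=\omega$ choose $r''$. These lifts form a cut system for $F^{-1}(Z)$ in $W$ which is transverse to $\widetilde\gamma$. If $\widetilde\gamma(s)$ lies on this system, then $\gamma(s)\in\bigcup_z r_z$ and $s\neq s_0$. This gives the strict inequality.
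\end{proof}

\section{Quadratic polynomials with free subgroups}

In this section we prove Theorem \ref{thm-quad}. We will work with generalized polynomial-like mappings in the sense of \cite{LM93}, of the following form:
\begin{equation}\label{equ:g}
g:U_0\cup U_1\cup U_2\to V.
\end{equation}
Here $V$ is a round disk, $U_0$, $U_1$, $U_2$ are Jordan domains with pairwise disjoint closures contained in $V$, the map $g:U_0\to V$ is proper of degree two with critical point $0$, and $g:U_i\to V$ is conformal for $i=1,2$. Let $K(g)=\bigcap_n g^{-n}(V)$. This set is compact. We denote by $h:V\to U_1$ the inverse of $g|_{U_1}$ and by $\alpha$ its fixed point, so that $h^k\to\alpha$ uniformly on $V$.

The next lemma is an easy case of the theory of Branner and Hubbard \cite{BH92}. We include the proof.

\begin{lema}\label{lem:Cantor}
Suppose that $0\in K(g)$ and that $\alpha$ lies in the closure of the orbit of $0$. Then $K(g)$ is totally disconnected.
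\end{lema}

\begin{proof}
For $x\in K(g)$ let $Y_n(x)$ be the component of $g^{-n}(V)$ containing $x$. These pieces are Jordan domains, any two of them are nested or disjoint, and $Y_{n+1}(x)\Subset Y_n(x)$. Let $\mu>0$ be the smallest modulus of the annuli $V\setminus\overline U_i$. If $g^n:Y_n(x)\to V$ has degree at most $N$, then $Y_n(x)\setminus\overline{Y_{n+1}(x)}$ has modulus at least $\mu/N$. By the Gr\"{o}tzsch inequality, it suffices to bound this degree for infinitely many $n$, since then $\bigcap_nY_n(x)=\{x\}$.

If the orbit of $x$ never enters some piece $Y_l(0)$, then the degree is at most $2^l$ for all $n$. Otherwise, by the assumption on the orbit of $0$, the orbit of $x$ enters $Y_m(\alpha)=h^m(V)$ for every $m$. Let $j$ be the first entry time. The pieces $g^i(Y_{j+m}(x))$ with $0\leq i\leq j$ are pairwise disjoint, since an inclusion between two of them would give an earlier entry. Thus at most one of them contains $0$. As $g^m:Y_m(\alpha)\to V$ is conformal, the degree is at most two for $n=j+m$.
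\end{proof}

\begin{proof}[{Proof of Theorem \ref{thm-quad}}]
The real example is constructed in Steps 1 to 3, and the remaining statements are deduced from it in Step 4.

\vskip0.1cm
\textbf{Step 1.} \textit{A real family with three branches.}
Let $V=\{|z|<3/2\}$. For real $c$ close to $-2$, let $\alpha_c$ and $\beta_c$ be the fixed points of $Q_c$ close to $-1$ and $2$ respectively. Since $\overline V$ is disjoint from $P(Q_{-2})=\{-2,2,\infty\}$, the components of $Q_{-2}^{-n}(V)$ are mapped conformally onto $V$, and their diameters tend to zero as $n\to\infty$. Fix a large \emph{odd} integer $n_1$. For $c$ close to $-2$, let $U_1$ be the component of $Q_c^{-n_1}(V)$ containing $\alpha_c$, and let $U_2=-U_1$. Both are mapped conformally onto $V$ by $Q_c^{n_1}$, and $U_1\subset\{|z+1|<1/4\}$.

Let $\psi_c(z)=\sqrt{z-c}$, with the principal branch of the square root. Then $\psi_c^k\to\beta_c$ uniformly for $z\in V$ and $c$ near $-2$. The function $c+\beta_c$ changes sign at $c=-2$, where its derivative is $2/3$. Hence for large $k$ the equation $c=-\psi_c^k(\alpha_c)$ has a real solution $c_0$ close to $-2$. Fix such a $k$ and put $n_0=k+1$. For $c$ in a small open interval $\Lambda\ni c_0$, the small Jordan domain $-\psi_c^k(V)$ contains $c$. Its preimage $U_0$ under $Q_c$ is therefore a small Jordan domain containing $0$, and $Q_c^{n_0}:U_0\to V$ has degree two.

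Define $g_c=Q_c^{n_0}$ on $U_0$ and $g_c=Q_c^{n_1}$ on $U_1\cup U_2$. For $c\in\Lambda$ this is a map of the form \eqref{equ:g} which commutes with complex conjugation. Its inverse branch $h_c:V\to U_1$ fixes $\alpha_c$, and is \emph{decreasing} on $V\cap\R$ because $n_1$ is odd. Set
\begin{equation*}
\MP:=\{c\in\Lambda: g_c^N(0)=\alpha_c \text{ for some } N\geq1\},
\end{equation*}
and let $X$ be the closure of $\MP$ in $\Lambda$. Note that $c_0\in\MP$. Since $0\notin K(g_c)$ is an open condition, we have $0\in K(g_c)$ for all $c\in X$. Thus for $c\in X$ the critical values of all iterates of $g_c$ belong to $K(g_c)$.

Shrinking $\Lambda$ if necessary, we choose a domain $A\subset V$, disjoint from $\overline U_0\cup\overline U_1\cup\overline U_2$ for all $c\in\Lambda$, and two loops $a,b$ in $A$ which surround $U_1$ and $U_2$ respectively and freely generate $\pi_1(V\setminus\{\pm\alpha_c\})$.

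\vskip0.1cm
\textbf{Step 2.} \textit{Opening a given word.}
Let $w$ be a non-trivial reduced word in $a$ and $b$, and let $\gamma$ be a curve freely homotopic to $w$ in $A$. The set
\begin{equation*}
X_w:=\{c\in X:\gamma \text{ is opened by some iterate of } g_c\}
\end{equation*}
is open in $X$, since the lifts depend continuously on $c$. We claim that it is dense. Suppose on the contrary that an open interval $I\subset\Lambda$ meets $\MP$ but not $X_w$.

For $c\in\MP$, we call a point \emph{marked} if it is real and is mapped to $\alpha_c$ by some iterate of $g_c$. Consider all triples $(c,\delta,Z)$ such that
\begin{itemize}
\item $c\in\MP\cap I$;
\item $\delta$ is a lift of $\gamma$ under some iterate $g_c^m$ (it is closed and disjoint from $K(g_c)$); and
\item $Z$ is a finite set of marked points for which $\delta$ is essential.
\end{itemize}
Such triples exist, since we may take $\delta=\gamma$ and $Z=\{\pm\alpha_c\}$. Choose one for which $\|\delta\|_Z$ is minimal. Passing to a subset, we assume that $Z$ is tight.

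We may also assume that the $g_c$-orbit of $Z$ avoids $0$. Indeed, the marked points $h_c^k(-\alpha_c)$ have this property and approach $\alpha_c$ from both sides. If $z\in Z$ and $g_c^j(z)=\alpha_c$, then $g_c^j$ maps any real neighborhood of $z$ over at least one side of $\alpha_c$. Hence $z$ can be replaced by a nearby real point whose image under $g_c^j$ is some $h_c^k(-\alpha_c)$. Consequently, for real $s$ near $c$, the set $Z$ continues to a set $Z_s$ of real iterated preimages of $\alpha_s$ under $g_s$. The curve $\delta$ continues to a closed lift $\delta_s$ of $\gamma$ under $g_s^m$, the set $Z_s$ is tight for $\delta_s$, and
\begin{equation}\label{equ:semi}
\|\delta_s\|_{Z_s}\leq\|\delta\|_Z.
\end{equation}
Let $v_s$ be the \emph{leftmost} point of $Z_s$.

Take $N$ with $g_c^N(0)=\alpha_c$. For $(s,x)$ near $(c,0)$, the map $g_s^N(x)$ is a fixed iterate of $Q_s$, and can be written as $\varphi_s(x^2)$. Since $0$ is not periodic under $Q_c$, we have $\varphi_c'(0)\neq0$. Thus the maps $\varphi_s$ are univalent on a fixed disk around $0$, and their images contain a fixed neighborhood of $\alpha_c$. By Theorem \ref{thm:DH}(a), the function $\varphi_s(0)-\alpha_s$ changes sign at $s=c$. Since $h_s^k(v_s)-\alpha_s\to0$ uniformly, the equation
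\begin{equation*}
\varphi_s(0)=h_s^k(v_s)
\end{equation*}
has a real solution $s$ for all large $k$, and $s\to c$ as $k\to\infty$. Fix a large $k$ such that $(-1)^k\varphi_c'(0)>0$, together with the corresponding parameter $s$. Then $s\in\MP\cap I$.

Let $W=\{x:x^2\in\varphi_s^{-1}(h_s^k(V))\}$. The map
\begin{equation*}
F:=g_s^{N+k}:W\to V
\end{equation*}
is proper of degree two, with critical point $0$ and critical value $v_s$. By the choice of the parity of $k$ we have $F''(0)>0$. Therefore $F$ maps each half of the interval $W\cap\R$ onto $[v_s,3/2)$. As $v_s$ is the leftmost point of $Z_s$, all points of $F^{-1}(Z_s)$ are real, and hence marked. Since $s\notin X_w$, the map $F$ does not open $\delta_s$. By Lemma \ref{lem:reduction} and \eqref{equ:semi} we obtain a triple $(s,\widetilde\delta_s,F^{-1}(Z_s))$ with a smaller crossing number. This contradiction proves the claim.

\vskip0.1cm
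\textbf{Step 3.} \textit{The real example.}
The parameters $c\in X$ for which $\alpha_c$ lies in the closure of the $g_c$-orbit of $0$ form a $G_\delta$ set, which is dense since it contains $\MP$. By Step 2 and Baire's theorem, one such parameter $c_*$ belongs to $X_w$ for every non-trivial word $w$. Put $Q=Q_{c_*}$. By Lemma \ref{lem:Cantor}, the compact set $K(g_{c_*})\cap\R$ is nowhere dense in $\R$. Since $P(Q)\cap\C$ is covered by the images of this set under finitely many iterates of $Q$, it is totally disconnected.

We push $a$ and $b$ off $P(Q)$ by a homotopy in $A$. This does not affect which words are opened by the iterates of $g_{c_*}$. On each component of its domain, an iterate of $g_{c_*}$ is an iterate of $Q$. Hence every non-trivial word in $a$ and $b$ is opened by some iterate of $Q$, that is, $a$ and $b$ generate a free subgroup of $\IMG(Q)$.

The closure of the critical orbit of $Q$ contains a repelling fixed point. Thus $0\in J(Q)$, and $Q$ has no parabolic cycles. By Theorem \ref{thm-semi}, which is proved independently in \S\ref{subsec:semi}, the point $0$ is recurrent. As it is not periodic, $P(Q)\cap\C$ has no isolated points and is a Cantor set.

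\vskip0.1cm
\textbf{Step 4.} \textit{Other parameters and other degrees.}
Let $f$ be a polynomial such that $P(f)$ is totally disconnected and some $f^p$ has a quadratic-like restriction hybrid equivalent to $Q$. We show that $\IMG(f)$ contains a free subgroup. Let $D\supset K(Q)$ be a Jordan domain bounded by an equipotential of $Q$. If $D$ is small enough, there is an embedding $\phi:D\to\C$ with $f^p\circ\phi=\phi\circ Q$ on $Q^{-1}(D)\subset D$. Since $D\setminus P(Q)\hookrightarrow\C\setminus P(Q)$ is a homotopy equivalence, we may assume that $a$ and $b$ lie in $D$. After a further small homotopy, $\phi(a)$ and $\phi(b)$ avoid $P(f)$. If a word $w$ has a non-closed lift under $Q^n$, then the image of this lift under $\phi$ is a non-closed lift of $\phi(w)$ under $f^{pn}$. Therefore $\phi(a)$ and $\phi(b)$ generate a free subgroup of $\IMG(f)$.

For the parameters $c$ given by Theorem \ref{thm:DH}(b), the set $P(Q_c)\cap\C$ is the union of the images of the Cantor set $\phi(P(Q)\cap\C)$ under finitely many iterates of $Q_c$. It is thus a Cantor set, and the second statement follows.

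Finally, let $d\geq3$ and $f_\lambda(z)=z^2+\lambda+\varepsilon z^d$, where $|\lambda|\leq5$ and $\varepsilon>0$ is small. The restrictions of $f_\lambda$ to the component of $f_\lambda^{-1}(\{|z|<10\})$ containing $0$ satisfy the assumptions of Theorem \ref{thm:DH}(c). Hence one of them is hybrid equivalent to $Q$. The non-zero critical points have modulus $\rho=(2/(d\varepsilon))^{1/(d-2)}$, and their images have modulus at least $\rho^2/4>d\rho$. They escape to infinity, since $|f_\lambda(z)|>2|z|$ for $|z|\geq d\rho$. So $P(f_\lambda)$ is the union of a Cantor set and a countable closed set, and is totally disconnected. This completes the proof.
\end{proof}

\section{Disconnected Julia sets with dense critical orbits}

In this section we prove Theorem \ref{thm-dense} and check that its hypothesis is generic. No perturbation is needed in the proof, because a dense critical orbit already provides a critical value near every point of the Julia set.

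\begin{proof}[{Proof of Theorem \ref{thm-dense}}]
Let $B=\C\setminus K(f)$. The set $P(f)\cap B$ is closed and discrete in $B$. Hence $\Omega=B\setminus P(f)$ is connected, and the natural homomorphism $\pi_1(\Omega)\to\pi_1(B)$ is surjective. Since $J(f)\subset P(f)$, the domain $\Omega$ is a component of $\EC\setminus P(f)$. We show that this homomorphism factors through $\IMG(f)$.

Otherwise there is a curve $\gamma\subset\Omega$ which is not null-homotopic in $B$ and is not opened by any iterate of $f$. Let $G$ be the Green function of $K(f)$, and let $\varepsilon>0$ be a regular value smaller than $\min_\gamma G$. The set $\{G\leq\varepsilon\}$ is a finite union of disjoint closed Jordan disks, each of which meets $J(f)$. If $Z_0$ consists of one point of $J(f)$ from each disk, then $\{G>\varepsilon\}\hookrightarrow\C\setminus Z_0$ is a homotopy equivalence. So $\gamma$ is essential for $Z_0$.

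Consider all pairs $(\delta,Z)$, where $\delta$ is a lift of $\gamma$ under an iterate of $f$ and $Z\subset J(f)$ is a finite set for which $\delta$ is essential. Choose one for which $\|\delta\|_Z$ is minimal and $Z$ is tight. Let $\omega\in J(f)$ be a critical point with dense orbit. Moving one point of $Z$ slightly, we may assume that $f^m(\omega)\in Z$ for some $m\geq1$. The curve $\delta$ avoids $P(f)$ and is not opened by $f^m$. Since $f^{-m}(Z)\subset J(f)$, Lemma \ref{lem:reduction} applied to $f^m:\C\to\C$ gives a pair with a smaller crossing number, which is a contradiction.

Therefore $\IMG(f)$ maps onto $\pi_1(B)$. A disconnected filled Julia set has infinitely many components, so $\pi_1(B)$ is free of infinite rank. A surjection onto a free group splits, and the last statement follows.
\end{proof}

A marked critical point in a holomorphic family is called \emph{active} at a parameter if its iterates, as functions of the parameter, do not form a normal family in any neighborhood of it. The bifurcation locus is the set where some critical point is active \cite[Theorem 4.2]{Mc94}. The following fact goes back to \cite{Ly83}.

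\begin{lema}\label{lem:generic}
In a holomorphic family of polynomials $(f_\lambda)$ with marked critical points, the parameters for which $J(f_\lambda)$ contains a dense critical orbit form a residual subset of the bifurcation locus.
\end{lema}

\begin{proof}
It suffices to work in the closed set $\mathcal{A}$ where a given critical point $\omega$ is active. For a disk $D$, let $\mathcal{A}_D\subset\mathcal{A}$ be the union of two relatively open sets: the set where the orbit of $\omega$ meets $D$, and the relative interior of the set where $J(f_\lambda)\cap D=\emptyset$. Suppose that $\lambda\in\mathcal{A}$ and $J(f_\lambda)\cap D\neq\emptyset$. Then $D$ contains three repelling periodic points, which move holomorphically near $\lambda$. By Montel's theorem, $\omega$ lands on one of them at parameters arbitrarily close to $\lambda$. This relation does not hold identically, so these parameters belong to $\mathcal{A}$. Hence $\mathcal{A}_D$ is open and dense in $\mathcal{A}$.

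Let $D$ run over a countable base. For $\lambda\in\bigcap_D\mathcal{A}_D$, the closure of the orbit of $\omega$ contains $J(f_\lambda)$. An orbit in the Fatou set has only finitely many limit points in the Julia set, so $\omega\in J(f_\lambda)$.
\end{proof}

\section{Restrictions on subgroups}

In this section we first exclude free subgroups for semi-hyperbolic maps, and then exclude infinite Kazhdan subgroups for all rational maps.

\subsection{Semi-hyperbolic rational maps}\label{subsec:semi}

We follow the strategy used in \cite{Ne10} for contracting groups, which rests on the following alternative.

\begin{thm}[{\cite{Ne10}}]\label{thm:alternative}
Suppose that a group acts faithfully on a locally finite rooted tree $T$ and has a free subgroup. Then there are a free subgroup $H$ and a point $\xi\in\partial T$ such that one of the following holds:
\begin{enumerate}
\item[(a)] The stabilizer of $\xi$ in $H$ is trivial; or
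\item[(b)] $H$ fixes $\xi$, and no non-trivial element of $H$ acts trivially on a neighborhood of $\xi$.
\end{enumerate}
\end{thm}

We also need the basic expansion property of semi-hyperbolic maps. Disks and diameters are taken in the spherical metric.

\begin{thm}[{\cite{Ma93}, \cite{CJY94}, \cite{Yi99}}]\label{thm:Mane}
Let $f$ be a semi-hyperbolic rational map. Then every point of the Fatou set is attracted to an attracting cycle. Moreover, there are $r,C>0$, $\theta\in(0,1)$ and an integer $N$ such that for all $x\in J(f)$ and $n\geq0$, every component $W$ of $f^{-n}(B(x,r))$ satisfies
\begin{equation*}
\diam(W)\leq C\theta^n \text{\quad and\quad} \deg(f^n|_W)\leq N.
\end{equation*}
\end{thm}

\begin{proof}[{Proof of Theorem \ref{thm-semi}}]
Let $d$ be the degree of $f$. Suppose that $\IMG(f)$ has a free subgroup, and take $H$ and $\xi=(t_n)$ as in Theorem \ref{thm:alternative}. We may assume that $H$ is freely generated by two loops $a$ and $b$. These loops avoid the attracting cycles, which lie in $P(f)$. Hence there is $n_0$ such that $f^{-n}(a\cup b)$ is contained in the $r/2$-neighborhood of $J(f)$ for all $n\geq n_0$. We cut the lifts of $a$ and $b$ under $f^{n_0}$ into finitely many paths of diameter less than $r/2$. By Theorem \ref{thm:Mane}, there is $C_1$ such that all lifts of $a$ and $b$ under $f^n$ have diameter at most $C_1\theta^n$.

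For $R\geq1$, let $L_n(R)$ be the union of the lifts under $f^n$, starting at $t_n$, of all words in $a$ and $b$ of length at most $R$. This set is connected and $f(L_{n+1}(R))=L_n(R)$. Let $m=m(R)\geq n_0$ be the least integer such that $RC_1\theta^m<r/2$. Then
\begin{equation}\label{equ:ball}
L_m(R)\subset B(x,r) \text{\quad for some } x\in J(f).
\end{equation}
For $n\geq m$, the set $L_n(R)$ lies in one component of $f^{-(n-m)}(B(x,r))$. It therefore contains at most $Nd^m$ points of $f^{-n}(t)$. Since this bound does not depend on $n$, the words of length at most $R$ send $\xi$ to at most $Nd^{m(R)}$ different points. This number grows polynomially in $R$, while $H$ has at least $3^R$ such words. So case (a) is impossible.

In case (b), the lift of $a$ under $f^m$ starting at $t_m$ is closed, where $m=m(1)$. By \eqref{equ:ball} it lies in $B(x,r)$. Consequently, for every $n\geq m$ and every component $W$ of $f^{-(n-m)}(B(x,r))$, the element $a$ permutes the set $W\cap f^{-(n-m)}(t_m)$, which has at most $N$ points. Thus $a^{N!}$ fixes all descendants of $t_m$ in $T$, and acts trivially on a neighborhood of $\xi$. This is a contradiction.
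\end{proof}

\subsection{Subgroups with property (T)}

Property (T) turns finite orbits into expander graphs, whereas the orbits of an iterated monodromy group can be drawn on the sphere. We compare the two by means of the planar separator theorem.

\begin{thm}[{\cite{LT79}}]\label{thm:LT}
Let $\mathcal{G}$ be a planar graph with $\nu$ vertices, carrying non-negative weights of total mass one. Then its vertices can be partitioned into three sets $E$, $E'$ and $S$ such that no edge joins $E$ to $E'$, each of $E$ and $E'$ has mass at most $2/3$, and $\#S\leq\sqrt{8\nu}$.
\end{thm}

\begin{proof}[{Proof of Theorem \ref{thm-T}}]
Let $H\subset\IMG(f)$ have property (T). Then $H$ is generated by finitely many loops $\gamma_1,\dots,\gamma_k$, and there is $\kappa>0$ such that
\begin{equation}\label{equ:T}
\max_i\|\gamma_i u-u\|\geq\kappa\|u\|
\end{equation}
for every vector $u$ in every unitary representation of $H$ without non-zero invariant vectors \cite[Chapter 1]{BHV08}. Taking the loops polygonal, we may assume that they are edge paths of length less than $L$ in a finite simple graph $\Gamma\subset\EC\setminus P(f)$. Each $f^{-n}(\Gamma)$ is then a planar graph covering $\Gamma$.

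Let $O\subset f^{-n}(t)$ be an orbit of $H$ with $q$ elements, and let $\mathcal{G}\subset f^{-n}(\Gamma)$ be the union of the lifts of $\gamma_1,\dots,\gamma_k$ starting in $O$. This graph has at most $kLq$ vertices. Each vertex lies on at most $kL$ of the lifts, because a lift of $\gamma_i$ is determined by its position at any one time. We give mass $1/q$ to each point of $O$ and mass zero to the other vertices, and apply Theorem \ref{thm:LT}. If $q$ is large in terms of $k$ and $L$, then
\begin{equation*}
q/4\leq\#(E\cap O)\leq 2q/3.
\end{equation*}
A lift with exactly one endpoint in $E$ must meet $S$. Hence there are at most $kL\sqrt{8kLq}$ such lifts.

Let $u\in\ell^2(O)$ be the indicator function of $E\cap O$ minus its mean. Then
\begin{equation*}
\|u\|^2\geq 3q/16 \text{\quad and\quad} \|\gamma_iu-u\|^2\leq kL\sqrt{8kLq}\quad\text{for all } i.
\end{equation*}
Since $H$ is transitive on $O$, there is no non-zero invariant function with mean zero. By \eqref{equ:T}, the number $q$ is bounded in terms of $k$, $L$ and $\kappa$.

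The stabilizers in $H$ of the vertices of $T$ thus have bounded index. A finitely generated group has only finitely many subgroups of a given index, so the intersection of these stabilizers has finite index. This intersection is trivial, and therefore $H$ is finite.
\end{proof}

\end{document}
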